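# The shape of a random odd cutset in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peled asked for the scaling limit of a uniformly random odd cutset in $\mathbb Z^d$ with $n$ boundary edges, and suggested that it may contain a macroscopic cube. We show that, for $d$ large and $n\to\infty$, such a cutset is a cube of side $(n/2d^2)^{1/(d-1)}$, up to a fraction of its volume which decays faster than any power of $d$. We also determine the second-order term in the number of odd cutsets to the same precision.

## 1. Introduction and results

Call a vertex of $\mathbb Z^d$ even or odd according to the parity of its coordinate sum. A finite non-empty set $S\subset\mathbb Z^d$ is an *odd cutset* if $S$ and its complement are connected in the nearest-neighbor graph, and every vertex of $S$ with a neighbor outside $S$ is odd. The size of its edge-boundary $\partial S$ is then divisible by $2d$. Let $\mathrm{OddCut}_n(d)$ count the odd cutsets which contain the origin and satisfy $|\partial S|=n$. Feldheim and Spinka [FS] proved that the growth constant $\mu=\lim_n \mathrm{OddCut}_n(d)^{2d/n}$ exists and tends to $2$ as $d\to\infty$.

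Here we ask what these sets look like. Put
$$L:=(n/2d^2)^{1/(d-1)}.$$
Our main result is a shape theorem.

**Theorem 1.1.** *For every $\kappa>0$ and every sufficiently large $d$, there is $c_d>0$ such that the following holds for all sufficiently large multiples $n$ of $2d$. Let $S$ be uniformly distributed among the odd cutsets which contain the origin and have $n$ boundary edges. With probability at least $1-\exp(-c_dL^{d-2})$, some axis-parallel cube $Q$ of side $\lfloor L\rfloor$ satisfies*
$$|S\triangle Q|\le d^{-\kappa}|Q|.$$

The proof also gives the correction to exponential growth.

**Theorem 1.2.** *For every $\kappa>0$, every sufficiently large $d$ and all sufficiently large multiples $n$ of $2d$,*
$$\left(\tfrac34\right)^{(1+d^{-\kappa})\,d(d-1)L^{d-2}}\le \frac{\mathrm{OddCut}_n(d)}{\mu^{n/2d}}\le \left(\tfrac34\right)^{(1-d^{-\kappa})\,d(d-1)L^{d-2}}.$$

The exponent has a simple meaning. A flat axis-parallel sheet, with its local fluctuations, already attains the growth rate $\mu$, so entropy is lost only where the boundary bends. Every second vertex on a $(d-2)$-dimensional ridge costs a factor of about $3/4$, and a cube has $2d(d-1)$ ridges.

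The proof has three parts. A container argument bounds the entropy of all deviations from flatness, with the sharp constant $3/4$. A surgery argument shows that parallel sheets repel each other at every distance, which rules out layered shapes. Finally, an isoperimetric inequality between area and ridges singles out the cube.

### 1.1. Discussion

General cutsets with $n$ boundary edges number $d^{\Theta(n/d)}$, by work of Lebowitz–Mazel [LM] and Balister–Bollobás [BB]. Odd cutsets appear as phase boundaries for the hard-core model [GK, PS] and for height functions and $3$-colorings [Pe]. Peled [Pe] asked two questions about them: how many there are, and what their scaling limit is. For general cutsets the plausible limit is super-Brownian motion, whereas for odd cutsets he proposed a macroscopic cube in the interior. The first question was answered in [FS], where the second is restated as open. We know of no earlier result on it.

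Odd cutsets correspond to maximal independent sets, and the closest work in that setting is the enumeration for the Hamming cube by Kahn and Park [KP]. Our flat sheets are their canonical matchings. Like them, we combine Sapozhenko's approximation method [Sa] with a branching bound of Hujter–Tuza type [HT]. Surfaces whose energy is carried by ridges are known in physics as gonihedric; see Pietig–Wegner [PW]. They differ from Wulff droplets [Bo, CP], whose shape is governed by surface tension.

We also borrow Dobrushin's grouping of interface excitations by their projections [Do], the passage to a spread subfamily from [ALWZ, KZ], Maurey's sampling argument [Pi], and Matheron's dead leaves tessellation [Ma].

### 1.2. Open problems

Theorem 1.1 falls short of an exact scaling limit in two respects. For fixed $d$, its error $d^{-\kappa}$ does not vanish as $n\to\infty$, although we expect the limit to be exactly a cube. Also, as in the Wulff theorems of [Bo, CP], closeness is measured by volume. Long thin tentacles are not excluded, so we do not show that $S$ contains every vertex of a macroscopic cube.

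### 1.3. Notation

We write $N(U)$ for the set of neighbors of $U$, and $\mathrm{Ent}$ for entropy. Logarithms are natural. Distances are graph distances unless stated otherwise. Put $x:=1/\mu$ and $\beta:=\log(4/3)$. Let $\mathcal C_\nu$ be the family counted by $\mathrm{OddCut}_{2d\nu}(d)$, and let $c_\nu:=|\mathcal C_\nu|$.

By [FS, Theorem 1.1 and Proposition 2.1], for large $d$ we have $2\le\mu\le3$, and there is $j_0=j_0(d)$ such that
$$c_{\nu+\nu'+j_0}\ge c_\nu c_{\nu'}/(2\nu')^2. \tag{1.1}$$
Iterating (1.1) gives $c_\nu x^\nu=O_d(\nu^2)$.

**Constants.** Let $\delta:=d^{-\kappa'}$, where $\kappa'$ is large in terms of $\kappa$, and $d$ is large in terms of $\kappa'$. Constants $C,c$ do not depend on $d$; they may depend on $\kappa'$ unless called absolute. In Sections 4 and 5, $o(\cdot)$ refers to $d\to\infty$. Elsewhere $d$ is fixed.

### 1.4. Templates and stacks

The *phase* of $U\subset\mathbb Z^d$ is $\sigma_U:=\mathbf 1_{U\triangle\mathrm{Odd}}$. When it has finite support, the *deficiency* of $U$ is
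$$\operatorname{def}(U):=|\mathrm{Odd}\setminus U|-|U\setminus\mathrm{Odd}|.$$
Two vertices are *linked* if they are at distance $2$.

We identify $S\in\mathcal C_\nu$ with $I=S\triangle\mathrm{Odd}$. This is a maximal independent set, each of $I\cap\mathrm{Even}$ and $I\cap\mathrm{Odd}$ is connected by links, and $\operatorname{def}(I)=\nu$ by [FS, Lemma 1.3].

For a unit cube $K$ of dimension $j$, let $\operatorname{def}_K(U):=2^{j-1}-|U\cap K|$. Up to sign, this is the $j$-fold mixed difference of $\sigma_U$ over $K$. A *plaquette* is a unit square, and it is *perfect* if its deficiency is zero.

A *template* is a set inducing a graph of maximum degree at most one. Its edges are called *dimers*. A template has non-negative deficiency on every plaquette.

A *stack* is a template whose phase depends on at most one coordinate, which we regard as vertical. The horizontal hyperplanes across which the phase changes are its *sheets*. They divide the horizontal *layers* of $\mathbb Z^d$ into *gaps* of width at least $2$. The dimers of a stack are half of the edges crossing its sheets, in a checkerboard arrangement. A vertex outside a stack has at least $2d-1$ neighbors in it.

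The layers on either side of a sheet have *depths* $1,2,\dots$, and a vertex *touches* the sheet if its depth is at most $2$. Vertical lines are called *columns*.

**Lemma 1.3.**

(a) *If a unit $4$-cube is a disjoint union of four plaquettes which are perfect for a template, then all its plaquettes are perfect.*

(b) *Suppose that, in a ball of radius $2r+2$, all plaquettes are perfect for $U$ and no vertex of $U$ has two neighbors in $U$. Then $U$ agrees with a stack on the concentric ball of radius $r$.*

*Proof.* For (a), each parallel class consists of four plaquettes whose deficiencies are non-negative and sum to zero.

For (b), a ball contains the box spanned by its center and any of its points. Hence $\sigma_U(v)=\sum_if_i(v_i)$ on the large ball. As $\sigma_U$ takes only two values, at most one $f_i$ is non-constant on the ball of radius $r+1$. A gap of width one would give a vertex of degree two. ∎

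### 1.5. Organization

Section 2 studies one sheet and builds cubes from it. Section 3 states two propositions and derives the theorems from them. The first proposition is proved in Sections 4 and 5, and the second in Section 6.

## 2. A single sheet

Fix a stack $U_0$ with one sheet. Given an independent set $I$, call the vertices of $A=I\setminus U_0$ *wrong* and their neighbors *blocked*. A *surface* is a maximal independent set with finitely many wrong vertices and no finite link component.

A surface consists of $A$, all unblocked isolated vertices of $U_0$, and one unblocked endpoint of each dimer that has one. Compared with the case $A=\emptyset$, it therefore lacks
$$\Delta(A):=\#\{\text{entirely blocked components of }U_0\}-|A|$$
vertices. We have $\Delta(A)\ge0$, because a surface with $A=\emptyset$ is as dense as possible in every column.

For any set of this form, walking away from the sheet in vertical steps of length two shows the following.

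> **(E)** A non-wrong vertex in a finite link component lies within distance $1$ of the vertical segment joining some wrong vertex to the sheet.

The *shadow* $\mathrm{sh}(A)$ is the set of columns within distance $3$ of $A$. The *polymers* of $A$ are the classes generated by joining two wrong vertices whose shadows intersect.

Maximality can fail only within distance $2$ of $A$. Together with (E), this shows that being a surface is a conjunction of conditions on the disjoint shadows of the polymers. Define
$$W(A):=x^{\Delta(A)}\,2^{-\#\{\text{dimers in }\mathrm{sh}(A)\}}\cdot\#\{\text{traces on $\mathrm{sh}(A)$ of surfaces with wrong set }A\}.$$
Then $W\le1$, and $W$ is multiplicative over polymers.

For even $l$, the *pyramid* $P_l$ consists of the vertices, on both sides of the sheet, whose column lies in $[1,l]^{d-1}$ at distance more than $2\cdot\text{depth}+3$ from the complement of this box. Set
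$$Z_l:=\sum_{A\subset P_l}W(A),\qquad z_l:=(2x)^{l^{d-1}/2}Z_l .$$

The next lemma compares an arbitrary region of the sheet with a box. For a polymer $\xi$, let $r(\xi)$ be $|\mathrm{sh}(\xi)|$ plus the largest depth in $\xi$. Let $h$ be the binary entropy function.

**Lemma 2.1.** *Let $F\subset\mathbb Z^{d-1}$ be a finite set of columns containing $M$ dimers. Let $A$ be the wrong set of a random surface, taking finitely many values, with $\mathrm{sh}(A)\subset F$. Let $p_\xi$ be the probability that $\xi$ is a polymer of $A$, and suppose that $\sum_\xi h(p_\xi)r(\xi)\le2^{-d}M$. Then, for every even $l$,*
$$\mathrm{Ent}(A)+\mathbb E\log W(A)\le \frac{2M}{l^{d-1}}\log Z_l+2^{-d}\Big(\frac{CdM}{l}+|\partial F|\Big).$$

*Proof.* We may assume $M\geq1$. Order the polymers. Let $\phi(\xi)$ be the entropy of the indicator of $\xi$ given the earlier indicators, plus $p_\xi\log W(\xi)$. The left-hand side equals $\sum_\xi\phi(\xi)$, and $\phi(\xi)\le h(p_\xi)$. If we keep only the polymers in a prescribed class, the resulting entropy plus expected log-weight is at least the sum of $\phi$ over that class.

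Order uniformly at random the translates $F+g$, with $g$ even, which meet $[1,l]^{d-1}$. Place an independent translated copy of $A$ on each. Keep a polymer if it lies in $P_l$ and its shadow misses all earlier translates. The kept polymers have disjoint shadows, and given the order, each reveals the copy it came from. By the variational inequality for $\log Z_l$, averaged over the order,
$$\log Z_l\ge\sum_\xi\phi(\xi)\,\frac{u(\xi)}{t(\xi)} .$$
Here $u(\xi)$ counts the even translates of $\xi$ inside $P_l$, and $t(\xi)$ counts the even translates of $F$ meeting $\mathrm{sh}(\xi)$.

A polymer's shadow is connected and contains a dimer, so $M\le t(\xi)\le M+r(\xi)|\partial F|$. Also $1-Cd\,r(\xi)/l\le 2u(\xi)/l^{d-1}\le1$. Hence
$$\frac{u(\xi)}{t(\xi)}=\frac{l^{d-1}}{2M}(1-\epsilon_\xi),\qquad 0\le\epsilon_\xi\le r(\xi)\Big(\frac{Cd}l+\frac{|\partial F|}M\Big),$$
and the lemma follows. ∎

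**Lemma 2.2.** *For all sufficiently large even $l$,*
$$\sum_{dl^{d-1}\le\nu\le(3l)^d}c_\nu x^\nu\ \ge\ z_l^{2d}\,\Big[(x+x^2)(2x)^{18}(1-e^{-cd})\Big]^{d(d-1)l^{d-2}}.$$

*Proof.* Let $Q$ be a cube of side $l+20$ with the origin as a central vertex. The set $\mathrm{Odd}\triangle Q$ has deficiency zero. Its non-trivial components are stars: an even vertex on exactly $j$ faces of $Q$ has $j$ leaves outside $Q$.

Form an independent set $I$ from the isolated vertices and, in each star, either the center or all the leaves. Under the weight $x^{\operatorname{def}(I)}$, these choices are independent with weights $x^j$ and $x$. Up to errors $O_d(l^{d-3})$, there are $d(d-1)l^{d-2}$ stars with $j=2$, and $18$ times as many with $j=1$ outside the central $l^{d-1}$ boxes of the faces.

Impose two conditions:

- every star centered within distance $5$ of a face of codimension three chooses its center;
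- every odd vertex on a ridge has a neighbor on that ridge which belongs to $I$.

The first costs a factor $\exp(-O_d(l^{d-3}))$. The second fails at a given vertex with probability at most $(3/4)^{2d-4}$, so by Harris' inequality its cost is absorbed in the factor $1-e^{-cd}$. Under these conditions $S=I\triangle\mathrm{Odd}$ is an odd cutset.

Finally, on the central box of each face put a surface whose wrong set lies in the corresponding pyramid. This has total weight $z_l$ per face. The pyramids are at mutual distance at least $10$, avoid the origin, and disconnect neither the interior nor the exterior of $Q$. Since surfaces have no finite link component, $S$ and $S^c$ remain connected. The range of $\nu$ follows from $\Delta\ge0$ and $\nu\le|S|$. ∎

## 3. Proof of the theorems

The first proposition attaches a template to any family of cutsets, and bounds the size of the family in terms of it. An *$r$-close pair* of $\Sigma\subset\mathbb Z^d$ is a pair of distinct edges of $\partial\Sigma$ lying on a common line within distance $r$. Put
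$$g_l:=2l^{1-d}\log z_l+2^{-d/2}/l.$$

**Proposition 3.1.** *We have $\log(\mu/2)\le2^{-1.8d}$. Moreover, for every non-empty $\mathcal B\subset\mathcal C_\nu$ there are a template $V$, with $\Sigma:=V\triangle\mathrm{Odd}$ finite, and non-negative integers $M,G,M_2,M_3,\dots$ such that, for every even $l$,*
$$\log(|\mathcal B|x^\nu)\le-(1-\delta)\beta\operatorname{def}(V)-G-\sum_{\ell}2^{-2d\ell}M_\ell+Mg_l. \tag{3.1}$$
*In addition:*

1. *$|\nu-M|\le2^{-d}M+O_d(G)$ and $|\partial\Sigma|=2M+O_d(G)$;*
2. *$\Sigma$ has $O_{d,r}(G+\sum_{\ell\le r}M_\ell)$ $r$-close pairs;*
3. *some $S\in\mathcal B$ satisfies $|S\triangle\Sigma|=O_d(M+G)$.*

The second proposition is deterministic.

**Proposition 3.2.** *Fix a large $d$. Consider a sequence of templates $V$ with $\Sigma=V\triangle\mathrm{Odd}$ finite and $|\partial\Sigma|=2d\lambda^{d-1}$, where $\lambda\to\infty$. Suppose that $\operatorname{def}(V)=O(\lambda^{d-2})$ and that, for each $r$, there are $O_r(\lambda^{d-2})$ $r$-close pairs. Then*
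$$\operatorname{def}(V)\ge(1-o(1))\,d(d-1)\lambda^{d-2}.$$
*There are absolute constants $C,c>0$ with the following property. If also $\operatorname{def}(V)\le(1+\varepsilon)d(d-1)\lambda^{d-2}$ for a fixed $0<\varepsilon\le d^{-C}$, then eventually $|\Sigma\triangle Q|\le d^C\varepsilon^c\lambda^d$ for some cube $Q$ of side $\lfloor\lambda\rfloor$.*

*Proof of Theorems 1.1 and 1.2.* Write $\nu=dL^{d-1}$ and $T(\nu):=\beta d(d-1)L^{d-2}$.

*A flat sheet attains the growth constant.* Lemma 2.2 and $c_\nu x^\nu=O_d(\nu^2)$ give $\limsup_l g_l\le0$. Letting $l\to\infty$, we see that (3.1) also holds without its last term.

Conversely, suppose that $g_l<0$ for some $l$. Then (3.1) and property 1, with $\mathcal B=\mathcal C_\nu$, make $c_\nu x^\nu$ exponentially small in $\nu$, contrary to the definition of $\mu$. Thus
$$\log z_l\ge-2^{-d/2}l^{d-2}\qquad\text{for all even }l. \tag{3.2}$$

*Upper bounds.* Consider any sequence of families $\mathcal B\subset\mathcal C_\nu$ with $\nu\to\infty$ and $|\mathcal B|x^\nu\ge e^{-2T(\nu)}$. By (3.1), each of $\operatorname{def}(V)$, $G$ and $M_\ell$ (for fixed $\ell$) is $O(L^{d-2})$. So Proposition 3.2 applies, and eventually $|(\lambda/L)^{d-1}-1|\le2^{1-d}$. Its first assertion gives, for large $\nu$,
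$$c_\nu x^\nu\le e^{-(1-2\delta)T(\nu)}. \tag{3.3}$$

Now let $\mathcal B$ be the family of cutsets violating the conclusion of Theorem 1.1. Take $\varepsilon=4\sqrt\delta$, with $\kappa'$ so large that $d^C\varepsilon^c\le d^{-\kappa}/2$. By property 3, the second conclusion of Proposition 3.2 fails. Hence, for large $\nu$,
$$|\mathcal B|x^\nu\le e^{-(1+3\sqrt\delta)T(\nu)}. \tag{3.4}$$

*Lower bound.* By Lemma 2.2, (3.2) and the bound on $\mu$, for every large even $l$ there is $\nu'\ge dl^{d-1}$ with
$$c_{\nu'}x^{\nu'}\ge \exp\big(-(1+\delta)T(dl^{d-1})\big).$$
By (3.3), $\nu'\le(1+4\delta)dl^{d-1}$. Thus every large $\nu$ admits $\nu'\in[(1-6\delta)\nu,(1-\delta)\nu]$ with $c_{\nu'}x^{\nu'}\ge e^{-(1+\delta)T(\nu)}$.

Apply (1.1), and repeat with the remainder $\nu-\nu'-j_0$ until it falls below a large constant. This gives
$$-\log(c_\nu x^\nu)\le(1+\delta)\sum_{i\ge0}T\big((6\delta)^i\nu\big)+O_d(\log^2\nu)\le(1+\sqrt\delta)\,T(\nu).$$
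Together with (3.3), this proves Theorem 1.2. Together with (3.4), it proves Theorem 1.1. ∎

## 4. Counting contours

### 4.1. Contours

Set $k:=\lfloor\sqrt d\rfloor$, $s:=\lfloor k^{1/3}\rfloor$ and $a:=\kappa'+103$. Partition $\mathbb Z^d$ into *blocks*, the translates of $\{0,1\}^k\times\{0\}^{d-k}$ by $(2\mathbb Z)^k\times\mathbb Z^{d-k}$. Their adjacency graph is a copy of $\mathbb Z^d$. Let $B(Y,r)$ be the union of the blocks within block-distance $r$ of a set $Y$ of blocks. Lemma 1.3(b) holds for block-balls, with the same proof.

A *pattern* is the trace of a stack on a block. Each block has $2k+2$ patterns. They have size $2^{k-1}$, and two of them share at most $2^{k-2}$ vertices.

Let $I$ correspond to a cutset. A pattern $P$ of the block $H$ *fits* if $|(I\cap H)\setminus P|\le d^a$. The block is *tame* if exactly one pattern fits, and *ambiguous* if several do. Let $\hat I$ be the union of the fitting patterns of the tame blocks.

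A block is *fat* if it is not tame, or if it contains a vertex of $\hat I$ with two neighbors in $\hat I$. A vertex of $I\setminus\hat I$ in a non-fat block is *stray*. A *lump* is a component of the set of fat blocks, where two are joined if their block-distance is at most $3$. The *box* of a lump is its bounding box.

**Lemma 4.1.** *Every plaquette avoiding the fat blocks is perfect for $\hat I$. Moreover, $\sigma_{\hat I}$ is a sum of functions, one for each lump. The function of a lump is supported in its box and is determined by $\hat I$ on the plaquettes meeting the lump.*

*Proof.* For the first claim, extend the plaquette to a $4$-cube within the same blocks and use Lemma 1.3(a).

Fix a lump. For $i\ne j$, let $f_{ij}$ be the mixed difference $\partial_i\partial_j\sigma_{\hat I}$ restricted to the plaquettes meeting the lump. A unit $3$-cube meets at most one lump, so $\partial_hf_{ij}=\partial_jf_{ih}$ for distinct $h,i,j$. By unique factorization of Laurent polynomials, $f_{ij}=\partial_i\partial_jf$ for a single finitely supported $f$.

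A finitely supported function with a vanishing mixed difference is zero. Hence $f$ vanishes on each coordinate hyperplane missing the lump, and these functions sum to $\sigma_{\hat I}$. ∎

Consider the blocks which are fat or contain a stray vertex, and join two of them if their block-distance is at most $100$. In a component, choose by a fixed rule a maximal set $Y$ of blocks with mutual distances at least $3$. The component then lies in $B(Y,2)$. Let $\Lambda$ consist of $B(Y,10)$ and the vertices of $\hat I$ adjacent to $\hat I\cap B(Y,10)$.

We call $\gamma=(Y,\Lambda,I\cap\Lambda)$ a *contour* of $I$, with *domain* $\Lambda$. For $U\subset\Lambda$, put
$$\operatorname{def}(U):=\sum_{H\subset B(Y,10)}\operatorname{def}_H(U)+\big|\Lambda\setminus(B(Y,10)\cup U)\big|.$$
Call a set *sparse* if each of its vertices has at most $100$ of its vertices within block-distance $2$. A contour determines three quantities:

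- its *weight* $w(\gamma):=2^{-\operatorname{def}(I\cap\Lambda)}$;
- its *energy* $E(\gamma)$, the least deficiency of a template $V\subset\Lambda$ which agrees with $\hat I$ on $\Lambda\setminus B(Y,5)$;
- its *size* $\|\gamma\|$, which is $d$ times its number of fat blocks plus the largest size of a sparse set of its stray vertices.

Note that $\|\gamma\|\ge|Y|$. The rest of this section proves the following estimate.

**Proposition 4.2.** *For every block $y$,*
$$\sum_{\gamma:\ y\in Y}w(\gamma)\,e^{(1-\delta)\beta E(\gamma)}\,2^{1.98d\|\gamma\|}\le1 .$$

### 4.2. Preliminaries

Let $\psi(U)$ be the least number of vertices whose deletion turns $U$ into a template.

**Lemma 4.3.** *For finite $U\subset\mathbb Z^d$, the sum $z(U)$ of $2^{-|U\setminus J|}$ over the maximal independent subsets $J$ of $U$ is at most $(3/4)^{\psi(U)}$.*

*Proof.* Use induction. If $v$ has degree $j\ge3$, branching on whether $v\in J$ gives
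$$z(U)\le\tfrac12(\tfrac34)^{\psi-1}+2^{-j}(\tfrac34)^{\psi-j}=(\tfrac34)^\psi\big(\tfrac23+(\tfrac23)^j\big)\le(\tfrac34)^\psi .$$

Both sides are multiplicative over components, so it remains to treat paths and even cycles. For both families the values on $m$ vertices satisfy $z_m=\frac12z_{m-2}+\frac14z_{m-3}$.

For paths, $z_0=z_1=z_2=1$ and $\psi=\lfloor m/3\rfloor$, so the bound follows by induction. For cycles, $\psi=\lceil m/3\rceil$. The values at $m=4,6,8,9,10$ are $\frac12,\frac7{16},\frac38,\frac{21}{64},\frac{19}{64}$. These satisfy the bound, and the recurrence extends it to all $m\ge11$. ∎

We use two theorems on the hypercube.

- **Huang [Hu].** A subset of $\{0,1\}^j$ with more than $2^{j-1}$ vertices induces a vertex of degree at least $\sqrt j$.
- **Friedgut–Kalai–Naor [FKN].** A Boolean function with Fourier weight $\epsilon$ above level one differs from a function of at most one coordinate on at most a $C\epsilon$ fraction of the cube.

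**Lemma 4.4.** *Let $U$ be a subset of a block $H$ with maximum degree at most $s$, having $\pi$ vertices of degree at least two. Let $P$ be a nearest pattern, $m:=|U\triangle P|$ and $b_H:=\operatorname{def}_H(U)+\delta\pi/s$. Then $\operatorname{def}_H(U)\ge0$, and the following hold.*

(a) *$m\le Ck^2\operatorname{def}_H(V)$ for every template $V\subset U$.*

(b) *If $m\le d^a$, then $|U\setminus P|=o(m)$ and $\operatorname{def}_H(U)=(1-o(1))m$.*

(c) *At most $Cb_H$ vertices of $H\setminus U$ have at most $k/2$ neighbors in $U$.*

(d) *If $m>d^a$, then some set $U'$, described by $Ckd^{-a}m$ bits, satisfies $|U'\triangle U|\le Cb_H+e^{-k/9}m$.*

*Proof.* Non-negativity is Huang's theorem.

(a) For each pair of directions, the plaquette deficiencies of $V$ lie in $\{0,1,2\}$ and sum to $\operatorname{def}_H(V)$. So $\sigma_V$ has Fourier weight at most $k^22^{-k}\operatorname{def}_H(V)$ above level one. Apply [FKN], and note that $|U\setminus V|\le\operatorname{def}_H(V)$.

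(b) A vertex of $U\setminus P$ has at least $k-1-s$ neighbors in $P\setminus U$. On the other hand, $m$ vertices of a hypercube span at most $\frac12m\log_2m$ edges.

For (c) and (d), let $r$ be a large constant and $j=r^2$. Let $K$ be a uniformly random $j$-dimensional subcube of $H$, and put $X=\operatorname{def}_K(U)$. Call $K$ bad if $U\cap K$ has a vertex of degree at least $r$. This has probability at most
$$\pi2^{j-k}(js/k)^r\le2^{-k}\delta\pi/s .$$
If $K$ is not bad, then $X\ge0$ by Huang's theorem. Since $\mathbb EX=2^{j-k}\operatorname{def}_H(U)$ and $X$ is a bounded integer,
$$\mathbb P(X\ne0\text{ or $K$ is bad})\le C2^{-k}b_H. \tag{4.1}$$

(c) If $v$ is such a vertex, then with probability at least $c2^{-k}$ it lies in $K$ and has no neighbor in $U\cap K$. Huang's theorem for $(U\cap K)\cup\{v\}$ then shows that $X\ge1$ or $K$ is bad. Now use (4.1) and $|K|\le C$.

(d) Let $\Pi$ be the projection onto Fourier levels at most $k/4$, and use the counting norm. We have
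$$\mathbb EX^2=4^j\sum_T\hat\sigma_U(T)^2\,\mathbb P(T\text{ contains the directions of }K).$$
Thus (4.1) gives $\|\sigma_U-\Pi\sigma_U\|^2\le Cb_H$.

The function $\Pi\sigma_U-\sigma_P$ is a sum of $m$ vectors $\pm\Pi\mathbf 1_v$, each of squared norm $2^{-k}\sum_{i\le k/4}\binom ki\le e^{-k/8}$. Estimate this sum by rescaling $\lceil d^{-a}m\rceil$ independently sampled terms. The expected squared error is at most $d^ae^{-k/8}m$. Fix a sample achieving this bound, and round the resulting estimate of $\sigma_U$ to $\{0,1\}$. The description consists of $P$, $m$ and the sample. ∎

### 4.3. Containers

Fix a contour $\gamma$. A set $U\subset\Lambda$ is *proper* if $U\subset\hat I$ outside $B(Y,2)$ and $U=\hat I$ on $\Lambda\setminus B(Y,3)$. A *container* is a proper set $U\supset I\cap\Lambda$, of maximum degree at most $s$, such that $\operatorname{def}_H(U)\ge2^{k-3}$ for each ambiguous block $H$ of $\gamma$.

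Containers exist: take $I$ on $B(Y,3)$ and $\hat I$ elsewhere. The set $I\cap\Lambda$ is a maximal independent subset of every container. Put
$$b(U):=\operatorname{def}(U)+\delta\psi(U).$$

Given $U$, let $m_H$ be the distance from $U\cap H$ to the nearest pattern. Call a block $H\subset B(Y,10)$ *smooth* if $m_H\le d^a$. The nearest pattern then fits and $H$ is not ambiguous, so $H$ is tame with that pattern. Call $H$ *rough* if it is fat or not smooth.

**Lemma 4.5.** *Let $U$ be a container and $b=b(U)$. Then $\sum_Hm_H\le d^{a-101}b$, there are at most $d^{-99}b$ rough blocks, $d\|\gamma\|\le b$, and*
$$e^{(1-\delta)\beta E(\gamma)}\,2^{1.98d\|\gamma\|}\le2^{\operatorname{def}(U)}\,(4/3)^{\psi(U)}\,e^{-b/200}.$$

*Proof.* Let $V\subset U$ be a template with $|U\setminus V|=\psi(U)$. The deleted vertices lie in $B(Y,4)$, and $\operatorname{def}(V)\le b/\delta$. Lemma 4.4(a) gives the first claim. In particular, at most $d^{-101}b$ blocks are not smooth.

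Suppose that a fat block and all its neighbors are smooth. These blocks contain a three-vertex path of $\hat I$. The path and the patterns it meets involve at most five coordinates. Flipping an even number of the other block coordinates gives at least $2^{k-6}$ disjoint copies of the path in $\hat I$. All but $3d^a$ of them lie in $U$, and so meet $U\setminus V$. There are therefore at most $Cd2^{-k}\psi(U)$ such fat blocks. This proves the second claim.

Call a block *deep* if no rough block is within block-distance $2$, and let $D$ be the sum of $\operatorname{def}_H(U)$ over deep blocks. Take a sparse set of stray vertices. At most $Cd^{-95}b$ of them are within block-distance $4$ of a rough block. By Lemma 1.3(b), each of the others has at least $2d-1-s$ neighbors in $\hat I\setminus U$. These neighbors lie in deep blocks, and at most $200$ are shared with other members of the set. By Lemma 4.4(b),
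$$2d\|\gamma\|\le D+o(b). \tag{4.2}$$
This proves the third claim.

Define $V'$ to be $\hat I$ on deep blocks, $V\cap\hat I$ on the other non-rough blocks, and $V$ elsewhere. On the closed neighborhood of any vertex, either $V'\subset V$, or all blocks are non-rough and $V'\subset\hat I$. So $V'$ is a template. By Lemma 4.4(b),
$$E(\gamma)\le\operatorname{def}(V')\le\operatorname{def}(U)-D+\psi(U)+o(b).$$

Combine this with (4.2) and $\beta<0.99\log2$. The logarithm of the left side in the last claim is at most $0.99\log2\cdot\operatorname{def}(U)+(1-\delta)\beta\psi(U)+o(b)$, as required. ∎

**Lemma 4.6.** *One can choose a container $U(\gamma)$ for each contour so that the following holds uniformly in $m\ge d$. The number of triples $(Y,\Lambda,U(\gamma))$ with $y\in Y$ and $b(U(\gamma))\le m$ is $e^{o(m)}$.*

*Proof.* Let $U_0$ be a container minimizing $b$, and let $b_0=b(U_0)$. We construct a container $U$ from a record of $o(b(U))$ bits. Since $b_0\le b(U)$, items costing $o(b_0)$ bits are affordable. So is a choice of at most $d^{-c}b(U)$ elements from a known set of size at most $d^Cb(U)$. Smoothness and roughness below refer to $U_0$.

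*Step 1: the background.* The set $Y$ is connected at range $104$ and $|Y|\le b_0/d$, so it costs $O(|Y|\log d)$ bits. Record the rough blocks and which of them are smooth. Record $\hat I$ on all blocks within block-distance $35$ of a rough block.

If $y'\in Y$ has no rough block within block-distance $24$, then $\hat I$ agrees with a stack on $B(y',11)$, and this costs $O(\log d)$ bits. We now know $\hat I$ on $B(Y,11)$, and hence $\Lambda$.

There are at most $2^{3-k}b_0$ ambiguous blocks. For each, record two fitting patterns and the at most $2d^a$ vertices of $I$ outside their intersection.

*Step 2: an approximation.* Let $\tilde U$ be given by Lemma 4.4(d) on the non-smooth blocks, and by $\hat I$ elsewhere. Remove the vertices outside $B(Y,2)\cup\hat I$, so that $\tilde U$ is proper.

At most $(s+1)\psi(U_0)$ vertices of $U_0$ have degree at least two, so $\sum_Hb_H\le2b_0$. By Lemmas 4.4 and 4.5, this step costs $o(b_0)$ bits and
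$$|\tilde U\triangle U_0|\le Cb_0. \tag{4.3}$$

*Step 3: coarse pruning.* To *prune* at $v\in I$ is to record $v$ and delete $N(v)\cap B(Y,3)$ from $\tilde U$. Afterwards $v$ has at most one neighbor in $\tilde U$, by properness.

Prune as long as some $v\in I\cap\Lambda$ has more than $d/2$ neighbors in $\tilde U$. Then continue as long as some such $v$ has more than $k/4$. Each pruning deletes at most $s$ vertices of $U_0$. Hence (4.3) persists, and the two rounds have at most $Cb_0/d$ and $Cb_0/k$ prunings. The first round costs $O(kb_0/d)$ bits.

For the second round, let $V_0\subset U_0$ be a template with $|U_0\setminus V_0|=\psi(U_0)$. When this round begins, its candidates have between $k/4$ and $d/2$ neighbors in $\tilde U$. Such a vertex is adjacent to $\tilde U\triangle V_0$, or lies in a plaquette which is imperfect for $V_0$. In the latter case, by Lemma 1.3(a), it is within distance $4$ of one of the at most $k^2b_0/\delta$ imperfect plaquettes contained in blocks. So there are at most $d^Cb_0$ candidates, and this round is affordable.

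*Step 4: completion.* Add to $\tilde U$ all vertices of $B(Y,2)\cup(\hat I\cap\Lambda)$ which have at most $k/4$ neighbors in $\tilde U$. The result $U_1$ is proper and contains $I\cap\Lambda$.

Each added vertex belongs to $U_0\setminus\tilde U$, or is counted by Lemma 4.4(c), or has at least $k/4$ neighbors in $U_0\setminus\tilde U$ within its own block. Thus $|U_1\triangle U_0|\le Cb_0$.

*Step 5: fine pruning.* In each ambiguous block, retain only vertices which lie in both recorded patterns or were recorded in Step 1. Prune as long as some $v\in I\cap\Lambda$ has more than $s$ neighbors in the current set. Then delete all vertices of degree more than $s$. The result $U$ is a container.

The number of prunings is at most
$$|U_1\setminus U|/s=(\operatorname{def}(U)-\operatorname{def}(U_1))/s\le Cb(U)/s .$$
They occur at vertices of degree more than $s$ in $U_1$. Each such vertex is in or adjacent to $U_1\setminus U_0$, so there are at most $Cdb_0$ candidates. This step is therefore affordable too. ∎

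*Proof of Proposition 4.2.* By Lemma 4.3, the contours with a given triple $(Y,\Lambda,U)$ have total weight at most $2^{-\operatorname{def}(U)}(3/4)^{\psi(U)}$. By Lemmas 4.5 and 4.6, the sum is at most $\sum_{m\ge d}e^{o(m)-(m-1)/200}\le1$. ∎

## 5. Separating the sheets

This section proves Proposition 3.1. We first freeze some contours, so that the remaining ones are rare and lie on a deterministic arrangement of sheets. We then distribute the remaining fluctuations among single sheets and apply Lemma 2.1.

### 5.1. The core

Put $\hat w(\gamma):=w(\gamma)e^{(1-\delta)\beta E(\gamma)+2\|\gamma\|}$. Extend $w,\hat w$ multiplicatively, and $E,\|\cdot\|$ additively, to sets of contours. Let $\mathcal B_\Gamma$ consist of the members of $\mathcal B$ having all the contours in $\Gamma$.

Choose $\Gamma$ to maximize $|\mathcal B_\Gamma|/\hat w(\Gamma)$, and let $I$ be uniform in $\mathcal B_\Gamma$. Set $G:=\|\Gamma\|$. From now on, $\Lambda$ denotes the union of the domains in $\Gamma$, so $|\Lambda|\le2^{o(d)}G$. Comparing with the empty set of contours gives
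$$\log|\mathcal B|\le\mathrm{Ent}(I)-\log w(\Gamma)-(1-\delta)\beta E(\Gamma)-2G. \tag{5.1}$$
The contours of $I$ outside $\Gamma$ are *free*. By maximality, a given set $\mathcal K$ consists of free contours with probability at most $\hat w(\mathcal K)$.

Give each contour a *root*, a vertex in one of the blocks of $Y$. Let $R:=d^{2/3}$. The domain of $\gamma$ and the boxes of its lumps lie within distance $R\|\gamma\|/2$ of its root. Also, some connected set of at most $R\|\gamma\|$ vertices contains the root and passes within distance $R$ of every vertex of the domain.

Let $X_0$ be the union of the balls of radius $R\|\gamma\|$ about the roots of the free contours. Obtain $X_{i+1}$ from $X_i$ by replacing each component $K$ with its neighborhood of radius $2\operatorname{diam}K$. The components of $X_2$ are called *units*.

For a vertex $v$, let $m_v$ be the largest size $\|\mathcal K\|$ of a set of free contours whose roots lie, together with $v$, on a connected set of at most $d^{3/4}\|\mathcal K\|$ vertices. Set $m_v=0$ if there is no such set.

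**Lemma 5.1.**

(a) *$\mathbb P(m_v=m)\le2^{-1.96dm}$ for all $m\ge1$.*

(b) *Let $v$ be within distance $10\operatorname{diam}X$ of a unit $X$. Then $\operatorname{diam}X\le CRm_v$. Moreover, $\|\mathcal K\|\le m_v$ for every set $\mathcal K$ of free contours in $X$ whose roots lie on two connected sets of total size at most $CR\|\mathcal K\|$.*

*Proof.* (a) There are $2^{o(d)m}$ choices for the connected set, the roots on it, and the individual sizes. For each choice, Proposition 4.2 bounds the sum of $\hat w(\mathcal K)$ by $2^{-1.97dm}$.

(b) For $i\le2$, each component $K$ of $X_i$ contains a set $\mathcal K_K$ of free contours with $\operatorname{diam}K\le CR\|\mathcal K_K\|$, whose roots lie on a connected set of size at most $CR\|\mathcal K_K\|$. For $i=0$, take a chain of distinct balls joining two farthest points. For $i=1,2$, take a chain of distinct components of $X_{i-1}$ and use induction. Joining the connected sets for $\mathcal K_X$ and $\mathcal K$ to $v$ now shows that $m_v\ge\|\mathcal K_X\cup\mathcal K\|$. ∎

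For $\tau\ge1$, the *record at $v$ with threshold $\tau$* is empty if $m_v<\tau$. Otherwise it consists of $m_v$ and the restriction of $I$ to the ball of radius $d^{3/4}m_v$ about $v$. This ball has $2^{o(d)m_v}$ vertices, and contains every unit as in (b) together with its neighbors. By (a),
$$\mathrm{Ent}(\text{record})+10\,\mathbb E[\text{recorded volume}]\le2^{-1.95d\tau}. \tag{5.2}$$

**The background.** Sum the functions of Lemma 4.1 over the lumps of $\Gamma$. The sum is deterministic, and agrees with $\sigma_{\hat I}$ outside the boxes of the free lumps. Any given ball of radius $10k$ misses $X_0$ with positive probability. The sum is therefore the phase of a set $\Theta$, which inherits these local properties from $\hat I$:

- on each domain in $\Gamma$, it agrees with the set $\hat I$ of that contour;
- outside the fat blocks of $\Gamma$, it is a union of patterns, has degrees at most one, and has only perfect plaquettes;
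- none of its edges joins $\Lambda$ to $\Lambda^c$.

Let $\mathcal D$ be the set of dimers of $\Theta\setminus\Lambda$, and let $M:=|\mathcal D|$. For $e\in\mathcal D$, write $m_e:=m_v$, where $v$ is its upper endpoint. Here "up" is the positive coordinate direction.

Call $e$ *$\ell$-close* if the next phase change of $\Theta$ below $e$ on its line is at distance $\ell$, and $\operatorname{dist}(e,\Lambda)\ge5\ell$. Necessarily $\ell\ge2$. Let $M_\ell$ count the $\ell$-close dimers. We always write $t:=\lfloor\ell/2\rfloor$.

Obtain $V$ from $\Theta$ by inserting, in each domain of $\Gamma$, a template attaining $E(\gamma)$. Then $V$ is a template and $\operatorname{def}(V)=E(\Gamma)$. Property 2 and the estimate on $|\partial\Sigma|$ follow because $V$ is locally a stack away from $\Lambda$.

A *bare* set is the union of the deterministic set $I\cap\Lambda$ with a maximal independent subset of $\Theta\setminus\Lambda$. There are $2^M$ bare sets, each of deficiency
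$$\nu_0:=M-\log_2w(\Gamma).$$

### 5.2. Wrong vertices and crossings

Call the vertices of $I\setminus(\Theta\cup\Lambda)$ *wrong*. Each is a stray vertex of a free contour, or lies in the box of a free lump. In particular, it is at distance at least $R/2$ from $X_0^c$. Away from the wrong vertices, $I$ agrees with a bare set.

The set $\Gamma$ is non-empty, since otherwise the origin would always be wrong. Hence $I$ has an even vertex in $\Lambda$.

A unit $X$ is *remote* if $\operatorname{dist}(X,\Lambda)>10\operatorname{diam}X$. By Lemma 1.3(b), $\Theta$ agrees with a stack $U$ on and around a remote unit. Neither $I\cap\mathrm{Even}$ nor $I\cap\mathrm{Odd}$ is contained in $X$, so each link component of the wrong vertices in $X$ is linked to a vertex of $U$. It therefore touches a sheet. It also lies in a single gap, since gaps have width at least two.

Consequently, the records with threshold $1$ at the vertices of $\Lambda$ and the dimers of $\mathcal D$ cover all units containing wrong vertices. With $\epsilon:=2^{-1.9d}$, (5.2) gives
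$$\mathrm{Ent}(I)\le M\log2+\epsilon(M+G).$$
It also shows that the expected distance from $I$ to the nearest bare set is at most $\epsilon(M+G)$. This proves properties 1 and 3, as well as $|\nu-\nu_0|\le\epsilon(M+G)$ and $M\le2\nu+G$.

By (5.1), $\log|\mathcal B|\le\nu(\log2+4\epsilon)$. Taking $\mathcal B=\mathcal C_\nu$ gives
$$\log(\mu/2)\le2^{-1.8d}. \tag{5.3}$$

It remains to prove (3.1). We *discard* a unit if it is not remote, or if it contains an $\ell$-close dimer $e$ with $m_e>1.1t$. The other units are *retained*.

A *crossing* of a finite gap is a link path of wrong vertices in that gap, which starts at a vertex touching the lower sheet and ends at one touching the upper sheet.

**Lemma 5.2.** *In a retained unit, at most one gap is crossed. Suppose that a gap of width $\ell$ is crossed.*

(a) *If $t\le9$, the wrong vertices of the unit form one crossing with exactly $t$ vertices.*

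(b) *If $t\ge10$, there are three vertical links which are used by every crossing.*

*Proof.* Near a crossing, the unit contains an $\ell$-close dimer $e$. Thus $m_e\le1.1t$.

Shorten a crossing as follows. Whenever it enters the box of a free lump, jump to its last vertex in that box. What remains is a sequence of distinct boxes and runs of stray vertices. Each run belongs to one contour. The box of a lump with $f$ blocks has diameter at most $Rf$ and meets at most $6f$ layers. So the contours involved have their roots on a connected set of size at most $CR$ times their total size.

Do this for two crossings, not necessarily distinct, and let $\mathcal K$ be the set of contours involved. Put $n_h=3$ if layer $h$ meets one of the boxes used. Otherwise let $n_h$ be the number of remaining stray vertices in layer $h$, truncated at $3$. A set with at most three vertices per layer is sparse. By Lemma 5.1(b),
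$$\sum_hn_h\le\|\mathcal K\|\le m_e\le1.1t .$$

Number the layers of a crossed gap $1,\dots,\ell$. Then $n_h+n_{h+1}\ge1$ for $1\le h<\ell$, so this gap contributes at least $t$ to the sum. Two crossed gaps would violate the bound for the narrower one.

If $t\le9$, then $\|\mathcal K\|=m_e=t$ already for a single crossing. By Lemma 5.1(b), the unit has no further contour. So it has no fat block and exactly $t$ stray vertices. This proves (a).

Let $t\ge10$. By Menger's theorem, we can choose the two crossings so that they share only links common to all crossings. At least $0.9t-2$ indices $2\le h<\ell$ have $n_h=0$, while at most $0.2t+1$ indices $1\le h<\ell$ have $n_h+n_{h+1}\ge2$. Hence $(n_{h-1},n_h,n_{h+1})=(1,0,1)$ for at least $0.7t-3>3$ indices $h$. Both crossings pass such a layer by the same vertical link. ∎

### 5.3. Splitting a unit

For a sheet $\Pi$, with specified phases on its two sides, let $U_\Pi$ be the stack having only that sheet. Fix a retained unit $X$ with stack $U$. For every sheet $\Pi$ of $U$, we construct a surface $J_\Pi$ relative to $U_\Pi$. Its wrong set will lie in $X$, and its shadow will meet $\Pi$ inside $X$. On $X$, we will have
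$$\mathbf 1_I-\mathbf 1_U=\sum_\Pi(\mathbf 1_{J_\Pi}-\mathbf 1_{U_\Pi})+\mathbf 1_{\mathrm{Cut}}, \tag{5.4}$$
where $\mathrm{Cut}$ is empty or is a single vertex outside $I$.

Call a vertex *outer* if it is within distance $10$ of $X^c$. A link component is *anchored* if it contains an outer vertex.

**Uncrossed gaps.** Suppose that case (a) of Lemma 5.2 does not occur. Group together the two sheets of the crossed gap, if there is one, and let every other sheet form a group by itself. For a group $\mathcal G$, let $U_{\mathcal G}$ be the stack with only its sheets. Let $A_{\mathcal G}$ be the union of the wrong components in $X$ which touch them. These sets partition the wrong vertices in $X$.

Let $J_{\mathcal G}$ consist of $A_{\mathcal G}$, the isolated vertices of $U_{\mathcal G}$ with no neighbor in $A_{\mathcal G}$, and a choice of dimer endpoints. The choice copies $I$ on dimers meeting $X$, and takes an arbitrary endpoint of every other dimer. No vertex is adjacent to two different sets $A_{\mathcal G}$, so (5.4) holds with groups in place of sheets and with $\mathrm{Cut}=\emptyset$.

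We claim that $J_{\mathcal G}$ is a maximal independent set whose link components are all anchored. Call a vertex of $(I\cap X)\setminus J_{\mathcal G}$ *foreign*. Such a vertex lies outside $U_{\mathcal G}$, touches no sheet of $\mathcal G$, and is not linked to $A_{\mathcal G}$. So all its neighbors lie in $U_{\mathcal G}\cap J_{\mathcal G}$. In particular, it is not linked to any vertex of $J_{\mathcal G}$.

Maximality could fail only at a vertex $v\notin U_{\mathcal G}\cup A_{\mathcal G}$ at distance $2$ from $A_{\mathcal G}$. Neither $v$ nor any of its neighbors is foreign. Hence the maximality of $I$ provides a neighbor of $v$ in $J_{\mathcal G}$.

From a non-outer vertex of $J_{\mathcal G}\cap I$, follow a link path of $I$ to its first outer vertex. This path stays in $J_{\mathcal G}$. A non-outer vertex of $J_{\mathcal G}\setminus I$ has a foreign neighbor, and the corresponding path from that neighbor is entirely foreign. The neighbors of this path form a link-connected subset of $J_{\mathcal G}$ containing an outer vertex. This proves the claim.

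For a group consisting of one sheet $\Pi$, set $J_\Pi:=J_{\mathcal G}$.

**A wide crossed gap.** Let $\mathcal G$ consist of a lower sheet $\Pi_-$ and an upper sheet $\Pi_+$, and write $J=J_{\mathcal G}$. By symmetry, assume that the wrong vertices in the gap are odd.

Delete one of the three links of Lemma 5.2(b) from the link graph of $J\cap\mathrm{Odd}$. Let $O_+$ be the union of the components containing a vertex which touches $\Pi_+$ or lies above it. Let $O_-$ be the union of the others. Then $O_-$ contains all odd vertices of $J$ which touch $\Pi_-$ or lie below it. The deleted link is the only link between $O_-$ and $O_+$, and at most one component is not anchored. There are two cases.

- For some choice of the link, there is an unanchored component, which we call the *pocket*. Fix such a choice and move the pocket to the other set. Now no link joins $O_-$ to $O_+$, and we put $\mathrm{Cut}=\emptyset$.
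- Otherwise, choose one of the three links uniformly at random, and let $\mathrm{Cut}$ be its midpoint.

In both cases all link components of $O_\pm$ are anchored, and $N(O_-)\cap N(O_+)=\mathrm{Cut}$. Define
$$J_{\Pi_\pm}:=O_\pm\cup\big(\mathrm{Even}\setminus N(O_\pm)\big).$$
Then (5.4) holds.

The set $J_{\Pi_-}$ is maximal. Indeed, an odd vertex $v\notin O_-$ with $N(v)\subset N(O_-)$ would belong to $J$, hence to $O_+$, and would give $2d$ common neighbors. The even vertices of $J$ remain in $J_{\Pi_-}$, and remain anchored. The new even vertices form $N(O_+)\setminus\mathrm{Cut}$. They are anchored along link paths of $O_+$, because the cut vertex has only one neighbor in $O_+$. The same applies to $J_{\Pi_+}$.

**These sets are surfaces.** The vertical segments from a wrong component to a sheet which it touches lie well inside $X_1$. By the argument for (E), so do the pocket and its neighbors. Hence every wrong vertex of $J_\Pi$ lies in a component of $X_1$ meeting $\Pi$. Its segment to $\Pi$ is therefore at distance at least $R$ from $X^c$. By (E), a finite link component of $J_\Pi$ could not be anchored. So there is none, and the shadow is located as required.

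**A narrow crossed gap.** In case (a), the crossing has only $t$ vertices, so it cannot meet both the first and the last layer of the gap. Make it the wrong set of the upper sheet if it meets the last layer, and of the lower sheet otherwise. All other sheets have empty wrong sets, and dimer endpoints are copied from $I$ as before.

On the sheet receiving the crossing, maximality at depth one is inherited from $I$. At larger depth, nine wrong vertices cannot block all the neighbors of another vertex. Nor can they enclose a vertex, which escapes along a horizontal direction not used by the crossing. The crossing itself is linked to a dimer endpoint across the sheet. So we again obtain surfaces.

On the other sheet of the gap, the crossing blocks exactly one dimer endpoint. With this vertex as $\mathrm{Cut}$, (5.4) holds. Finally, in the surface of that other sheet, we resample the chosen endpoint of this dimer uniformly at random.

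### 5.4. The entropy estimate

Let $\Pi$ range over all sheets, in all directions and with both assignments of phases. Let $F_\Pi$ be the set of columns whose two vertices next to $\Pi$ lie outside $\Lambda$ and have the same phases in $\Theta$ as in $U_\Pi$. The sets $F_\Pi$ contain $M$ dimers in total, and $\sum_\Pi|\partial F_\Pi|\le Cd^2|\Lambda|$.

The surfaces which different retained units contribute to $\Pi$ have disjoint shadows in $F_\Pi$. They therefore combine into one surface $I_\Pi$, with wrong set $A_\Pi$. On dimers meeting a discarded unit we use a fixed endpoint, and on dimers meeting no unit we copy $I$. We keep only the restriction of $I_\Pi$ to the columns of $F_\Pi$.

Let $n_3$ count the units in which a link was chosen at random, and $n_2$ those in which a dimer was resampled. Let $\zeta$ consist of the records with threshold $1$ at the vertices of $\Lambda$, and those with threshold $\lfloor1.1t\rfloor+1$ at the $\ell$-close dimers. These records cover the discarded units.

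The pair $((I_\Pi)_\Pi,\zeta)$ determines $I$. Indeed, outside $\Lambda$ and the recorded balls, (5.4) says that $\mathbf 1_I$ is the positive part of $\mathbf 1_\Theta+\sum_\Pi(\mathbf 1_{I_\Pi}-\mathbf 1_{U_\Pi})$, with each term restricted to $F_\Pi$. The only exceptions are at resampled dimers, whose original state is forced by the wrong vertices. The random choices are then determined too. Thus
$$\mathrm{Ent}(I)+\mathbb E[n_2\log2+n_3\log3]\le\mathrm{Ent}((I_\Pi)_\Pi)+\mathrm{Ent}(\zeta).$$
Summing (5.4) shows that $\nu$ differs from $\nu_0+\sum_\Pi\Delta(A_\Pi)-n_2-n_3$ by at most twice the recorded volume.

Put
$$\Phi:=\mathrm{Ent}((A_\Pi)_\Pi)+\sum_\Pi\mathbb E\log W(A_\Pi).$$
By the definition of $W$,
$$\mathrm{Ent}((I_\Pi)_\Pi)+\sum_\Pi\mathbb E\Delta(A_\Pi)\log x\le M\log2+\Phi .$$

Since $\mu\le3$, the cuts counted by $n_3$ cause no loss. Each cut counted by $n_2$ loses $\log(\mu/2)\le2^{-1.8d}$, and $\mathbb En_2\le\sum_{\ell\le19}2^{-1.95dt}M_\ell$. Using (5.2) and $x\le1/2$, we obtain
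$$\mathrm{Ent}(I)+\nu\log x\le\log w(\Gamma)+M\log(2x)+\Phi+2^{-d}G+\sum_\ell2^{-2.1dt}M_\ell. \tag{5.5}$$

### 5.5. Repulsion

We now gain more than the last term of (5.5), by inserting configurations which the splitting never produces.

Let $e$ be an $\ell$-close dimer on $\Pi$, and let $\Pi'$ be the next sheet below it. The *spike* $\xi_e$ consists of the vertices at depths $2,4,\dots,2t$ below $\Pi$ in the column of $e$. We have $\Delta(\xi_e)=(2d-2)t$. The spike forces one dimer, and maximality excludes an exponentially small fraction of the other choices. By (5.3),
$$2^{-2dt-1}\le\tfrac14x^{(2d-2)t}\le W(\xi_e)\le2^{-(2d-2)t}.$$

**Lemma 5.3.** *If $\xi_e$ is a polymer of $A_\Pi$, then the column of $e$ belongs to $\mathrm{sh}(A_{\Pi'})$.*

*Proof.* Vertices which are wrong for $I_\Pi$ but not for $I$ arise only from pockets. If $\Pi$ receives a pocket, they lie beyond an adjacent sheet. If $\Pi$ loses a pocket, each lies at depth one or shares its layer with another vertex of its polymer. None of these can belong to the polymer $\xi_e$.

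So $\xi_e$ is a crossing in $I$, assigned entirely to the upper sheet. As it has no vertex at depth one, the gap is wide, and its lowest vertex $z$ belongs to a pocket which was moved to $O_+$.

The vertex $z$ blocks an endpoint of a dimer of $\Pi'$. The other endpoint is linked to $z$. If it were in $I$, it would belong to the pocket, and so to the polymer. It is therefore blocked by a wrong vertex below $\Pi'$. That vertex lies in $A_{\Pi'}$, within two columns of $e$. ∎

By greedy coloring, we can select a set of close dimers with three properties: they all have the same phase below them, their spikes have disjoint shadows on each sheet, and they carry at least a $d^{-7}$ fraction of $\sum_\ell2^{-2dt}M_\ell$.

A selected dimer $e$ is *available* if $\mathrm{sh}(\xi_e)$ misses both $\mathrm{sh}(A_\Pi)$ and $\mathrm{sh}(A_{\Pi'})$. By Lemma 5.1, this has probability at least $1/2$. For each available $e$, independently add $\xi_e$ to $A_\Pi$ with probability $W(\xi_e)/(1+W(\xi_e))$.

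The lower sheets $\Pi'$ have the opposite phases, so they receive no spikes. By Lemma 5.3, the added spikes can be recognized in the outcome. Hence $\Phi$ increases to a value
$$\Phi'=\Phi+\sum_e\mathbb P(e\text{ is available})\log(1+W(\xi_e))\ge\Phi+d^{-8}\sum_\ell2^{-2dt}M_\ell. \tag{5.6}$$

Map all the sets $F_\Pi$, with their wrong sets, to distant parts of a single sheet. We check the hypothesis of Lemma 2.1.

A polymer coming from a unit has a dimer $e\in\mathcal D$ in its shadow, and lies within distance $d^{3/4}m_e$ of $e$. Classify these polymers by $e$ and by the least $m\geq1$ such that the polymer lies within distance $d^{3/4}m$ of $e$. A class has total probability at most $2^{1-1.96dm}$. It has at most $\exp(2^{o(d)m})$ members, each with $r(\xi)\le2^{o(d)m}$. By concavity of $h$, these polymers contribute at most $2^{-1.9d}M$ to $\sum_\xi h(p_\xi)r(\xi)$. The added spikes contribute at most the same amount, since $h$ is subadditive.

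Lemma 2.1 now gives
$$M\log(2x)+\Phi'\le Mg_l+2^{-d/2}G.$$
Combining this with (5.1), (5.5) and (5.6) proves (3.1), and with it Proposition 3.1. ∎

## 6. An isoperimetric inequality for ridges

We prove Proposition 3.2 by counting corners in two-dimensional sections. Distances in this section are $\ell^\infty$ distances. Constants implicit in $O(\cdot)$ may depend on $d$ and on the sequence.

### 6.1. Corners

Tile $\mathbb Z^d$ by the translates of $\{0,1\}^d$ by $2\mathbb Z^d$. A *flaw* is a vertex whose tile has positive deficiency. There are $O(\lambda^{d-2})$ flaws. By Lemma 1.3(a), every plaquette without a flaw is perfect.

A *plane* of type $\{i,j\}$ is a coset of $\mathbb Ze_i+\mathbb Ze_j$. Draw the boundary of $\Sigma$ in a plane as a union of dual edges. It neither turns, ends nor crosses itself at a perfect plaquette.

Fix $\eta>0$. Call a plane *good* if:

1. it contains at most $K$ flaws;
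2. it contains at most $K'$ $10w$-close pairs, and at most $K'$ flaws lie within distance $10w$ of it;
3. at most $K''$ flaws lie within distance $5K'$ of it;
4. no two of its flaws are at a distance in $(w,w']$, where $w':=10^3(w+K'K'')$.

Choose $K$, and then $K'$ and $K''$ as functions of $w\ge10$, so that each of the first three conditions fails for at most $\eta\lambda^{d-2}$ planes. The planes satisfying the first condition contain $O(K\lambda^{d-2})$ pairs of flaws. Iterate $w\mapsto w'$ and use the pigeonhole principle. This gives a value of $w$, bounded independently of $\lambda$, for which only $O(\eta\lambda^{d-2})$ planes are not good.

A good plane is *excellent* if, for each transverse direction $h$, at least half of its translates by $e_h,2e_h,\dots,4K'e_h$ are good. All but $O(\eta\lambda^{d-2})$ planes are excellent.

In a good plane, the flaws form groups of diameter at most $w$, at mutual distances more than $w'$. Enlarge the bounding box of each group by $2$ on every side, and call the result a *window*. Outside the windows, the boundary consists of straight segments of length more than $w'/2$ joining windows.

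By condition 2, at most one segment leaves a window in each direction. The total number leaving it is even. So either the segments leave in opposite pairs, or exactly two leave and they are perpendicular. In the latter case the window is a *corner*. Let $p_{ij}$ count the corners in excellent planes of type $\{i,j\}$.

**Lemma 6.1.** $\operatorname{def}(V)\ge\frac12\sum_{i<j}p_{ij}$.

*Proof.* We first show that no tile meets corners of excellent planes of two different types.

Take a corner in an excellent plane, and let $z$ be the intersection of the two lines carrying its segments. Each line has boundary edges on one side of the window and non-boundary edges on the other. By condition 3, we can pick one of each kind within distance $w'/4$ of $z$, having no flaw within distance $4K'+1$. These edges keep their status under translation by $te_h$, for any transverse $h$ and $0\le t\le4K'$.

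In each such translate, both lines therefore pass next to a flaw within distance $w'/4+1$ of $z+te_h$. If the translate is good, these two flaws are within distance $w$ of each other, and hence within $w+1$ of $z+te_h$. So at least $2K'$ flaws lie within distance $w+1$ of the line $z+\mathbb Re_h$. Any plane containing the direction $h$ and sharing a tile with the corner then violates condition 2. This proves the claim.

Next fix a third direction $h$ for each type $\{i,j\}$. Thicken each corner to two layers in direction $h$, within its tiles. We claim that the resulting three-dimensional box has positive deficiency.

Call the edges between the two layers *rungs*. Outside the bounding boxes of the flaws, the phase does not change along rungs, since this holds at infinity and propagates through perfect plaquettes. Thus each rung on the border of the window contains exactly one vertex of $V$.

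Suppose that the box has deficiency zero. Then the $\{i,h\}$-plaquettes aligned with the tiles are perfect. Removing the two end rungs of each row shows that the other $\{i,h\}$-plaquettes are perfect too. So every unit $3$-cube in the box is half full, and all plaquettes of the window are perfect. This is impossible for a corner.

Each box arises from at most two corners. Distinct boxes of one type are disjoint unions of unit $3$-cubes contained in tiles, and boxes of different types share no tile. Summing deficiencies over tiles proves the lemma. ∎

### 6.2. From corners to area

Put $\theta:=1/(d-2)$. For a non-negative function $f$ on the lines in direction $i$, the functional Loomis–Whitney inequality [LW] gives
$$\sum f^{1+\theta}\le\prod_{j\ne i}\Big(\sum_{P\text{ of type }\{i,j\}}\ \max_{\text{lines in }P}f\Big)^{\theta}. \tag{6.1}$$

Let $2f_i$ count the edges of $\partial\Sigma$ on a line in direction $i$. Thus $f_i$ is integer-valued and $\sum_i\sum f_i=d\lambda^{d-1}$. In any plane, $f_i$ is at most twice the number of flaws. By (6.1), $\sum f_i^{1+\theta}=O(\lambda^{d-1})$.

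Call a line *regular* if all planes containing it are excellent and it misses their windows. Let $u_i$ equal $f_i$ on regular lines and $0$ elsewhere. Applying (6.1) to indicator functions shows that there are $O(\eta^\theta\lambda^{d-1})+O(w\lambda^{d-2})$ irregular lines with $f_i>0$.

Let $\eta\to0$ slowly as $\lambda\to\infty$, so that $Kw=o(\lambda)$. Hölder's inequality gives
$$\sum_i\sum u_i=(d-o(1))\lambda^{d-1}. \tag{6.2}$$

In a good plane, join parallel segments which leave a window on opposite sides. This produces monotone *strands* which end at corners, and each corner ends one strand in each direction. A regular line crosses $2u_i$ distinct strands, so each plane containing it has at least $4u_i$ corners.

Put $q_{ij}:=p_{ij}/(4\lambda^{d-2})$, and let $y_i$ be the geometric mean of $(q_{ij})_{j\ne i}$. By (6.1),
$$\sum u_i\le\sum u_i^{1+\theta}\le y_i^{1+\theta}\lambda^{d-1}. \tag{6.3}$$
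Write $\bar q$ and $\bar y$ for the averages of the $q_{ij}$ and the $y_i$. Lemma 6.1 says that
$$\operatorname{def}(V)\ge\bar q\,d(d-1)\lambda^{d-2}. \tag{6.4}$$

**Lemma 6.2.** *Let $D:=\frac1d\sum_i(\sqrt{y_i/\bar y}-1)^2\in[0,2]$. Then*
$$\bar q\ge\bar y\,(1+D/4)\qquad\text{and}\qquad\frac1d\sum_iy_i^{1+\theta}\le\bar y^{1+\theta}(1+D/10).$$

*Proof.* By continuity and scaling, assume that all $q_{ij}>0$ and $\bar y=1$. Average the inequality $q_{ij}\ge v+v\log(q_{ij}/v)$ over $i\ne j$, with $v=(y_i+y_j)/2$. This gives
$$\bar q-1\ge\operatorname*{avg}_{i\ne j}\Big[\tfrac12(y_i\log y_i+y_j\log y_j)-v\log v\Big]\ge\tfrac14\operatorname*{avg}_{i\ne j}(\sqrt{y_i}-\sqrt{y_j})^2 .$$
If $\rho\le1$ is the average of the $\sqrt{y_i}$, the right side is at least $(1-\rho^2)/2\ge(1-\rho)/2=D/4$.

For the second claim, average the elementary inequality
$$y^{1+\theta}-1-(1+\theta)(y-1)\le\frac{C\log d}{d}(\sqrt y-1)^2,\qquad0\le y\le d. \qquad ∎$$

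*Proof of Proposition 3.2.* By (6.2), (6.3) and Lemma 6.2,
$$\bar y\ge\frac{1-o(1)}{1+D/10}\qquad\text{and}\qquad\bar q\ge(1-o(1))(1+D/10).$$
With (6.4), this proves the first assertion.

Under the additional hypothesis, $\bar q\le1+\varepsilon$. Write $\approx$ for equality up to a factor $1\pm d^C\varepsilon^c$, with absolute constants that may change. The last display and Lemma 6.2 give $D\le11\varepsilon$ and $y_i\approx1$ for all $i$. Averaging the non-negative quantities $q_{ij}-1-\log q_{ij}$ then gives $q_{ij}\approx1$ for all $i\neq j$.

By (6.2) and (6.3), $\sum u_i\approx\sum u_i^{1+\theta}\approx\lambda^{d-1}$. Hence the set $\mathcal L_i$ of lines with $u_i=1$ has size $\approx\lambda^{d-1}$.

Choose a line uniformly from $\mathcal L_i$. Its plane of type $\{i,j\}$ lies in the set $\mathcal P_{ij}$ of excellent planes with at least four corners, and $|\mathcal P_{ij}|\le p_{ij}/4\approx\lambda^{d-2}$. By Han's inequality, the entropies of its $d-1$ planes sum to at least $(d-2)\log|\mathcal L_i|$. So each entropy is within $d^C\varepsilon^c$ of $\log(p_{ij}/4)$.

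It follows that $|\mathcal P_{12}|\approx p_{12}/4\approx\lambda^{d-2}$. By Pinsker's inequality, all but a $d^C\varepsilon^c$ fraction of the planes in $\mathcal P_{12}$ have exactly four corners and contain $\approx\lambda$ lines from each of $\mathcal L_1$ and $\mathcal L_2$.

Such a plane has two strands in each direction. Each strand crosses $\approx\lambda$ of these lines, and stays within distance $2Kw=o(\lambda)$ of a straight line. The four strands therefore bound an approximate rectangle, and the section of $\Sigma$ has area at least $(1-d^C\varepsilon^c)\lambda^2$. Consequently,
$$|\Sigma|\ge(1-d^C\varepsilon^c)\lambda^d,\qquad\text{while}\qquad|\partial\Sigma|=2d\lambda^{d-1}.$$

Ellis, Friedgut, Kindler and Yehudayoff [EFKY] proved that a finite set with $|\partial\Sigma|\le(1+\epsilon)2d|\Sigma|^{(d-1)/d}$ satisfies $|\Sigma\triangle Q|\le72d^{5/2}\sqrt\epsilon\,|\Sigma|$ for some cube $Q$. The edge-isoperimetric inequality gives $|\Sigma|\le\lambda^d$, so $|Q|\approx\lambda^d$. Replacing $Q$ by a concentric cube of side $\lfloor\lambda\rfloor$ completes the proof. ∎
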